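\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{cite}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Nonlinear coded caching reduces polynomial subpacketization to any root, and removes it for polynomially small caches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lampiris and Elia showed that $L$ transmitting antennas reduce the subpacketization of coded caching to about its $L$th root. We show that, asymptotically, nonlinear coding has this effect with one antenna. Any family of $K$-user placement delivery arrays with polynomial subpacketization and delay $\tau\ge2$ can be converted, for every fixed normalized cache size $\gamma>0$ and every $\delta>0$, into a scheme with subpacketization $K^{\delta}$ and delay $\tau^{O(1)}$. In particular, files of $K^{\delta}$ \emph{bits} allow a delay of $\exp((\log K)^{\delta})$, and hence a caching gain of $K^{1-o(1)}$ that exceeds every polynomial in the file size.

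We then turn to small caches. For every $\delta>0$ there is an $\eta>0$ such that $\gamma=K^{-\eta}$ allows a delay of $K^{\delta}$ with no subpacketization at all, even for one-bit files and for any library size. For every $\gamma\ge 1/K$, a delay of $K^{\delta}/\gamma$ is achievable with subpacketization polynomial in $1/\gamma$. As a consequence, three-party pointer jumping in the number-on-the-forehead model has a deterministic protocol with $O(n^{1-\eta})$ bits, for an absolute constant $\eta>0$. The best earlier bound that we know of is $O(n\log\log n/\log n)$.
\end{abstract}

\section{Introduction}\label{sec:intro}
\IEEEPARstart{I}{n} the coded caching problem of \cite{MN}, a transmitter holds $N$ files and serves $K$ receivers over a shared link. Each receiver has filled a cache, of size a fraction $\gamma$ of the library, before the requests are known. The algorithm of \cite{MN} serves any $K$ requests with normalized delay
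\begin{equation}\label{eq:MN}
T=\frac{K(1-\gamma)}{1+K\gamma},
\end{equation}
which for $N\ge K$ is optimal within a factor of about $2$ \cite{YMA}. The sum-DoF $K(1-\gamma)/T$ equals $1+K\gamma$, so the caching gain is $G=K\gamma$.

\subsection{Subpacketization bottleneck of coded caching}
This algorithm splits each file into $\binom{K}{K\gamma}\ge(1/\gamma)^{G}$ subpackets, so its gain is at most logarithmic in the file size. A similar loss affects decentralized caching \cite{SJTLD}. It is then natural to ask how much of the gain survives when files are short, especially when $\gamma$ is also small.

Most work on this question uses placement delivery arrays (PDAs) \cite{YCTC}, which describe uncoded placement followed by XOR delivery. The constructions in \cite{YCTC,TR} reduce the exponent of the subpacketization. The work in \cite{SZG} obtains constant delay with subexponential subpacketization, proves that PDAs cannot have constant delay with subpacketization $O(K)$, and raises the question of polynomial subpacketization. Using the Ruzsa--Szemer\'edi graphs of \cite{AMS}, the work in \cite{STD} obtains delay $K^{\delta}$ for $\gamma=K^{-\eta(\delta)}$, with subpacketization $K$. Recent constructions with linear subpacketization appear in \cite{CWWC,WPC}, and converses for PDAs in \cite{CHWW}. Linear schemes with coded placement are studied in \cite{CLTW}.

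These approaches share a ceiling. When the placement treats all files alike, the gain at subpacketization $S$ is at most $S$ if the placement is uncoded, and at most $S^2$ if the scheme is linear (Remark~\ref{rem:linear}).

\subsection{Coded caching with multiple transmitters}
With $L$ antennas, the sum-DoF $L+K\gamma$ is achievable \cite{SMK}. Lampiris and Elia \cite{LE} achieve it with subpacketization $\binom{K/L}{K\gamma/L}$. They run a single-antenna algorithm on groups of $L$ users, and separate the members of each group by zero-forcing. For fixed $\gamma$, this gives subpacketization $K^{O(1)}$ only when $L=\Omega(K/\log K)$. The linear-subpacketization scheme of \cite{STS} likewise needs $L\ge K\gamma$.

\subsection{Preview of results and paper outline}
We keep the grouping idea of \cite{LE}, but use many overlapping groupings, and replace zero-forcing by cancellation in two fields of different characteristic. For a single antenna and large $K$, this gives the following.
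\begin{itemize}
\item Any polynomial subpacketization of a PDA family can be reduced to $K^{\delta}$, at a polynomial cost in delay (Theorem~\ref{thm:root}). Unconditionally, $S\le K^{\delta}$ and $T\le\exp((\log K)^{\delta})$ are achievable together.
\item Delay $K^{\delta}$ at cache size $K^{-\eta(\delta)}$, which needs $S=K$ in \cite{STD}, is achievable with $S=1$ (Theorem~\ref{thm:small}), for a smaller constant $\eta(\delta)$.
\item For all cache sizes, the cost $(1/\gamma)^{G}$ can be replaced by $(1/\gamma)^{O(1)}$, at a loss of a factor $K^{\delta}$ in delay.
\item Three-party pointer jumping admits a polynomial saving over the trivial protocol.
\end{itemize}

The use of two characteristics is not new. Lemma~\ref{lem:poly} is a variant of the constructions in \cite{FW,BBR,Alon,Grolmusz}. Such constructions underlie matching vector codes \cite{Efremenko} and two-server private information retrieval \cite{DG}. The closest use is by Lubetzky and Stav \cite{LS}, who separate linear from nonlinear index coding. In index coding, however, the side information is chosen together with the demands. Here one small cache must work for all demands and must lead to a whole file. Lemma~\ref{lem:frames} and the scheme of Section~\ref{sec:scheme} are what make this possible.

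\paragraph*{Paper outline}
Section~\ref{sec:model} gives the model, Section~\ref{sec:scheme} describes the scheme, Section~\ref{sec:results} derives the main results, and Section~\ref{sec:concl} concludes. The appendix proves the two algebraic lemmas and constructs the PDAs that we need.

\subsection{Notation}
We write $[K]=\{1,\dots,K\}$, and $\ind{\cdot}$ for an indicator. For a string $x$ and a set $A$ of positions, $x_A$ is the restriction of $x$ to $A$. Logarithms are natural. A \emph{parity} of a file is an $\F_2$-linear function of its bits. For a bit $\beta\in\F_2$, we write $\widehat\beta\in\{0,1\}\subset\F_3$ for the same value viewed as a ternary symbol.

\section{System and channel model}\label{sec:model}
The library consists of files $W_1,\dots,W_N$ of $f$ bits each. In the placement phase, user $k\in[K]$ stores a function of the library of at most $\gamma Nf$ bits. In the delivery phase, user $k$ requests $W_{R_k}$, and the transmitter broadcasts at most $Tf$ bits over an error-free link. Each user must recover its file without error, for every library and all requests. As in \cite{MN}, the requests are known to all nodes, and their description is not counted in $T$.

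We design schemes for $f=S$ bits. Running such a scheme in parallel on each bit position gives a scheme for files made of $S$ subpackets of any common length, so we call $S$ the subpacketization.

A \emph{PDA} is an array $\pi(x,u)$ with rows $x\in\cX$ and columns $u\in[K_0]$. Each entry is a star $*$ or a label from a set $\Lambda$, and
\begin{equation}\label{eq:pda}
\pi(x,u)=\pi(x',u')\ne *,\ \ (x,u)\ne(x',u')\quad\Longrightarrow\quad \pi(x,u')=\pi(x',u)=*.
\end{equation}
In particular, no label is repeated in a column. The PDA has subpacketization $S_0=|\cX|$ and delay $|\Lambda|/S_0$. Its \emph{star fraction} is the largest fraction of stars in a column.

\section{Description of the scheme}\label{sec:scheme}
The scheme rests on two lemmas, both proved in the appendix. The first splits the task of separating users between two fields.

\begin{lemma}\label{lem:poly}
Let $m$ be a power of $2$, and let $w,s$ be positive integers with $s<mw$. There are coefficients $a_A\in\F_2$ and $a'_B\in\mathbb{Z}[1/2]$, indexed by the sets $A,B\subseteq[s]$ with $|A|<m$ and $|B|<w$, such that for strings $x,y$ of length $s$ over any alphabet,
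\[
P(x,y)=\sum_{A}a_A\ind{x_A=y_A},\qquad Q(x,y)=\sum_{B}a'_B\ind{x_B=y_B}
\]
satisfy $P(x,x)=1$ and $Q(x,x)=1$, while for $x\ne y$ at least one of $P(x,y)$, $Q(x,y)$ is zero.
\end{lemma}

Unless stated otherwise, we reduce the $a'_B$ modulo $3$. The second lemma supplies a binary code of low rate, which will keep the caches small.

\begin{lemma}\label{lem:frames}
Let $m\ge2$ be a power of $2$ and let $\gamma>0$. There are integers $w\ge2$ and $J$ such that, with $s=mw-1$, the following exist:
\begin{itemize}
\item for each $p\in[J]$, a basis $\mathbf{b}_{p,1},\dots,\mathbf{b}_{p,s}$ of $\F_3^s$ and a subspace $V_p\subset\F_3^s$ with $\dim V_p<w$;
\item a linear code $\cC\subset\F_2^J$ with $\dim\cC\le\gamma J/2$;
\item for each $e\in[J]$ and each $A\subseteq[s]$ with $|A|<m$, a codeword $c^{e,A}\in\cC$ with $c^{e,A}_e=1$, such that
\end{itemize}
\begin{equation}\label{eq:frames}
p\ne e,\ \ c^{e,A}_p=1\quad\Longrightarrow\quad \mathbf{b}_{e,i}\in V_p\ \text{ for all } i\in A.
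\end{equation}
\end{lemma}

Fix $m$ and $\gamma\in(0,1]$, and take the objects of the two lemmas. They do not depend on $K$. Put
\begin{equation}\label{eq:params}
\ell=\Big\lceil\frac{\log_3K}{s}\Big\rceil,\qquad K_0=3^{\ell(w-1)}\le 3^wK^{1/m},\qquad \epsilon=\frac{\gamma}{2(J2^s+2)}.
\end{equation}
The scheme uses any PDA $\pi$ with $K_0$ columns, $S_0$ rows, star fraction at most $\epsilon$, and delay at most $T_0$, where $T_0\ge1$.

\paragraph{Grouping}
Give the users distinct linear maps $I_k:\F_3^s\to\F_3^{\ell}$. For $e\in[J]$, let
\[
k^e=(I_k\mathbf{b}_{e,1},\dots,I_k\mathbf{b}_{e,s}).
\]
For each $e$, distinct users have distinct strings $k^e$. We use two kinds of groupings. Each has at most $K_0$ groups, and we assign distinct columns of $\pi$ to its groups.
\begin{itemize}
\item For $p\in[J]$, group the users by the restriction of $I_k$ to $V_p$. Let $u_p(k)$ be the column of user $k$.
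\item For $e\in[J]$ and $|B|<w$, group the users by $k^e_B$. Let $v_{e,B}(k)$ be the column of user $k$.
\end{itemize}

\paragraph{Rounds}
Choose a set $\cY\subseteq\Lambda^J$ of \emph{rounds} that meets every product $\Lambda_1\times\dots\times\Lambda_J$ with all $|\Lambda_p|\ge\epsilon S_0$. There are at most $2^{J|\Lambda|}$ such products, each of density at least $(\epsilon/T_0)^J$. A sample of $\lceil J|\Lambda|(T_0/\epsilon)^J\rceil$ independent uniform points misses a given product with probability at most $\exp(-J|\Lambda|)$. By the union bound, we can take
\begin{equation}\label{eq:rounds}
|\cY|\le 2JT_0S_0(T_0/\epsilon)^J.
\end{equation}

A round $y=(y_1,\dots,y_J)$ is \emph{available} to user $k$ if, for every $p$, the label $y_p$ occurs in column $u_p(k)$. We then write $x_p(k,y)$ for the row in which it occurs. Let $\cY_k$ be a maximal set of available rounds, any two of which differ in every coordinate. Then
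\begin{equation}\label{eq:Yk}
|\cY_k|\ge(1-2\epsilon)S_0.
\end{equation}
Indeed, otherwise each column $u_p(k)$ would contain at least $\epsilon S_0$ labels not yet used in coordinate $p$, and $\cY$ would supply one more round.

\paragraph{Subpacketization and caching}
Each file has $S=JS_0^2$ bits $W_n[z,p,x]$, indexed by $z\in\cX$, $p\in[J]$ and $x\in\cX$. We call $z$ the \emph{layer}. The \emph{active} layers of user $k$ are
\[
\cX_k=\{z:\ \pi(z,v_{e,B}(k))\ne *\ \text{ for all } e,B\},\qquad |\cX_k|\ge(1-J2^s\epsilon)S_0.
\]
For $z\in\cX_k$ and $y\in\cY_k$, the vector
\begin{equation}\label{eq:block}
\big(W_n[z,p,x_p(k,y)]\big)_{p\in[J]}\in\F_2^J
\end{equation}
is a \emph{block} of user $k$. By the choice of $\cY_k$, the blocks of one user are disjoint.

From every file, user $k$ stores all bits outside its blocks, together with the inner products of each block with a basis of $\cC$. By \eqref{eq:Yk}, the stored fraction is at most
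\[
J2^s\epsilon+2\epsilon+\frac{\dim\cC}{J}\le\gamma .
\]
We say that a parity is \emph{known} to user $k$ if it is a linear combination of stored bits.

\paragraph{Transmission}
Let $j$ be a user and let $p\ne e$. If $c^{e,A}_p=1$, then by \eqref{eq:frames} the column $u_p(k)$ determines $k^e_A$. Hence there is a function $\phi^{j,e}_p:[K_0]\to\F_2$ such that, for every user $k$,
\begin{equation}\label{eq:phi}
\phi^{j,e}_p(u_p(k))=\sum_{|A|<m}a_A\,c^{e,A}_p\,\ind{k^e_A=j^e_A}.
\end{equation}
For each user $j$, layer $z\in\cX$, round $y\in\cY$ and $e\in[J]$, the transmitter computes the parity
\begin{equation}\label{eq:beta}
\beta_j(z,y,e)=\sum_{p\ne e}\ \sum_{(x,u):\,\pi(x,u)=y_p}\phi^{j,e}_p(u)\,W_{R_j}[z,p,x]\ \in\F_2 .
\end{equation}
For each $y\in\cY$, $e\in[J]$, $|B|<w$ and $\lambda\in\Lambda$, it then broadcasts the ternary symbol
\begin{equation}\label{eq:tx}
X(y,e,B,\lambda)=\sum_{(j,z):\,\pi(z,v_{e,B}(j))=\lambda}\widehat{\beta}_j(z,y,e)\ \in\F_3 .
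\end{equation}
There are at most $|\cY|J2^sT_0S_0$ symbols, and each takes two bits. By \eqref{eq:rounds},
\begin{equation}\label{eq:perf}
S=JS_0^2,\qquad T\le 4J2^s\epsilon^{-J}\,T_0^{J+2}.
\end{equation}

\paragraph{Decoding --- what the cache reveals}
Fix a user $k$, a layer $z\in\cX_k$, a round $y\in\cY_k$ and an index $e\in[J]$. Every bit of $W_{R_k}$ that is not stored has the form $W_{R_k}[z,e,x_e(k,y)]$ for such a triple, so it suffices to recover this bit. We first show that for every user $j$, including $j=k$,
\begin{equation}\label{eq:key}
\beta_j(z,y,e)+P(k^e,j^e)\,W_{R_j}[z,e,x_e(k,y)]\quad\text{is known to user } k.
\end{equation}

Let $\omega\in\F_2^J$ be the block \eqref{eq:block} of the file $W_{R_j}$. For each $p$, one cell in the inner sum of \eqref{eq:beta} is $(x_p(k,y),u_p(k))$. For any other cell $(x,u)$, property \eqref{eq:pda} gives $\pi(x,u_p(k))=*$. The bit $W_{R_j}[z,p,x]$ then lies in no block of user $k$, so it is stored. By \eqref{eq:phi} and $c^{e,A}_e=1$, the remaining terms add up to
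\begin{align*}
\sum_{p\ne e}\phi^{j,e}_p(u_p(k))\,\omega_p
&=\sum_{A}a_A\ind{k^e_A=j^e_A}\big(\langle c^{e,A},\omega\rangle+\omega_e\big)\\
&=\sum_{A}a_A\ind{k^e_A=j^e_A}\langle c^{e,A},\omega\rangle+P(k^e,j^e)\,\omega_e .
\end{align*}
Each $\langle c^{e,A},\omega\rangle$ is known because $c^{e,A}\in\cC$. This proves \eqref{eq:key}.

\paragraph{Decoding --- removing out-of-group messages}
For each $B$, user $k$ takes the symbol \eqref{eq:tx} with $\lambda=\pi(z,v_{e,B}(k))$. Consider a term $(j,z')$ of this symbol. If its cell $(z',v_{e,B}(j))$ differs from $(z,v_{e,B}(k))$, then $\pi(z',v_{e,B}(k))=*$ by \eqref{eq:pda}. So $z'\notin\cX_k$, user $k$ stores the whole layer $z'$, and it can subtract the term. What remains is the group sum
\[
\sigma_B=\sum_{j:\ j^e_B=k^e_B}\widehat\beta_j(z,y,e).
\]

\paragraph{Decoding --- separating the users}
User $k$ now computes, in $\F_3$,
\begin{equation}\label{eq:final}
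\sum_{|B|<w}a'_B\,\sigma_B=\widehat\beta_k(z,y,e)+\sum_{j\ne k}Q(k^e,j^e)\,\widehat\beta_j(z,y,e).
\end{equation}
If $j\ne k$ and $Q(k^e,j^e)\ne0$, then $P(k^e,j^e)=0$ by Lemma~\ref{lem:poly}, so $\beta_j(z,y,e)$ is known by \eqref{eq:key}. The user subtracts these terms and obtains $\beta_k(z,y,e)$. Since $P(k^e,k^e)=1$, applying \eqref{eq:key} with $j=k$ gives the desired bit.

\subsection{Example of the cancellation}
\begin{example}\label{ex:small}
Take $m=w=2$ and $s=3$ in Lemma~\ref{lem:poly}, and write $E_i=\ind{k_i=j_i}$. We can use
\[
P=E_1+E_2+E_3\pmod 2,\qquad Q=(E_1+E_2+E_3-1)/2 .
\]
User $k$ adds its three group sums and subtracts the sum over all users. This removes every user that agrees with $k$ in exactly one position. Users that agree with $k$ in zero or two positions have $P=0$, and are removed with the cache. Thus $K$ users are separated by groupings that have only $K^{1/3}$ groups each.

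The direct way to realize $P$ is to use one bit $\omega_i$ for each grouping, so that the unknown part of $\beta_j$ is $\sum_iE_i\omega_i$, and to store $\omega_1+\omega_2$ and $\omega_2+\omega_3$. This stores $2/3$ of each block, and the fraction tends to $1$ as the number of terms of $P$ grows. Lemma~\ref{lem:frames} brings the fraction down to $\gamma/2$.
\end{example}

\section{Main results}\label{sec:results}
In all statements, the threshold for ``large $K$'' does not depend on $N$.

\begin{theorem}\label{thm:root}
Let $c\ge1$ and $\epsilon_0<1$ be constants, and let $\tau(\cdot)\ge2$ be nondecreasing. Suppose that for every large $q$ there is a PDA with $q$ columns, star fraction at most $\epsilon_0$, subpacketization at most $q^c$, and delay at most $\tau(q)$. Then for all $\gamma,\delta\in(0,1)$ there is a constant $C$ such that, for all large $K$ and all $N$, cache size $\gamma$ allows
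\[
S\le K^{\delta},\qquad T\le\tau(K)^{C}.
\]
\end{theorem}
\begin{proof}
Let $\mu=(1-\epsilon_0)/2$, and choose a power of two $m>2c/(\mu\delta)$. Take $J,s,\epsilon,K_0$ as in Section~\ref{sec:scheme}, and put
\[
t=\Big\lceil\frac{\log(1/\epsilon)}{2\mu^2}\Big\rceil,\qquad q=\big\lceil(2K_0^{1/t})^{1/\mu}\big\rceil .
\]
Here $t$ is a constant, $q\to\infty$, and $q\le K$ for large $K$. Apply Lemma~\ref{lem:product} of the appendix to the PDA with $q$ columns. The result has at least $K_0$ columns, of which we keep $K_0$. By Hoeffding's inequality its star fraction is at most $\exp(-2\mu^2t)\le\epsilon$. Its delay is at most $T_0=(\tau(K)+1)^t$, and by \eqref{eq:params},
\[
S_0\le q^{ct}=O(K_0^{c/\mu})=O(K^{c/(\mu m)}).
\]
Use this PDA in the scheme. By \eqref{eq:perf}, $S=O(K^{2c/(\mu m)})$, which is at most $K^{\delta}$ for large $K$. Also $T=O((\tau(K)+1)^{t(J+2)})$, which is at most $\tau(K)^C$ for a suitable $C$ because $\tau\ge2$.
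\end{proof}

\subsection{Effective gains for short files}
\begin{corollary}\label{cor:main}
For all $\gamma,\delta\in(0,1)$, all large $K$ and all $N$, the delay
\[
T\le\exp\big((\log K)^{\delta}\big)
\]
is achievable with files of $S\le K^{\delta}$ bits.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:root} to the PDAs of Lemma~\ref{lem:ball} of the appendix, with $\theta=\delta/6$.
\end{proof}

Letting $\delta$ tend to zero slowly, we obtain a caching gain of $K^{1-o(1)}$ with files of $K^{o(1)}$ bits.

\begin{remark}\label{rem:constant}
For bounded $\tau$, Theorem~\ref{thm:root} keeps the delay bounded. So if PDAs can achieve constant delay with some polynomial subpacketization at some cache size below $1$, then constant delay is achievable with subpacketization $K^{\delta}$ at every fixed cache size. By \cite{SZG}, PDAs themselves cannot do this even with subpacketization $O(K)$. We do not prove the hypothesis here.
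\end{remark}

\begin{remark}\label{rem:linear}
Our placement applies the same map to every file. Among such schemes, with $N\ge K$ and $\gamma<1$, Corollary~\ref{cor:main} needs both coded placement and nonlinearity. Take distinct requests. If the placement is uncoded, some subpacket index is missing from at least $(1-\gamma)K$ caches. The corresponding requested subpackets are in none of these caches, so $TS\ge(1-\gamma)K$.

Next, suppose the scheme is linear over one field, with $S$ symbols per file. Set the unrequested files to zero, so that the broadcast is $\sum_j\mathbf{A}_jW_{R_j}$ with $TS\times S$ matrices $\mathbf{A}_j$. Suppose $\mathbf{A}_k=\sum_{j\ne k}\alpha_j\mathbf{A}_j$, and let $\mathbf{v}\ne0$ lie in the kernel of the placement map of user $k$. This user cannot distinguish $W_{R_k}=\mathbf{v}$, $W_{R_j}=-\alpha_j\mathbf{v}$ from the zero library. Hence the $\mathbf{A}_j$ are linearly independent, and $TS^2\ge K$.
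\end{remark}

\subsection{Small caches without subpacketization}
\begin{theorem}\label{thm:small}
For every $\delta\in(0,1)$ there is an $\eta>0$ such that, for all large $K$, all $N$ and all $\gamma\ge K^{-\eta}$, the delay $T\le K^{\delta}$ is achievable with one-bit files, and hence with files of every size.
\end{theorem}
\begin{proof}
We take a tensor power of one fixed instance of our scheme.

\emph{Step 1: the fixed instance.} Corollary~\ref{cor:main} gives an instance of the scheme of Section~\ref{sec:scheme} with $K_*\ge2^{12}$ users, cache size $1/64$, files of $S_*$ bits, and $\rho\ge1$ broadcast symbols, such that $S_*\rho\le K_*^{\delta/5}$.

Enlarge the space of parities known to user $k$ to a space $Z_k$ of dimension $D=\lfloor S_*/64\rfloor$. By \eqref{eq:key}, the parities $\beta_k(z,y,e)$ with $z\in\cX_k$ and $y\in\cY_k$, viewed as linear forms on $\F_2^{S_*}$, span all forms modulo $Z_k$. So there is a basis $\psi_{k,1},\dots,\psi_{k,S_*}$ of the forms whose first $D$ members span $Z_k$ and whose other members are such parities.

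Fix $i>D$. The decoder of user $k$ for $\psi_{k,i}$ forms a linear combination of the $\rho$ symbols \eqref{eq:tx} and subtracts known terms. Let $M_i(k,j)\in\F_3$ be the coefficient, in this combination, of the term of user $j$ that carries $\psi_{j,i}$. It is the inner product of a vector in $\F_3^{\rho}$ that depends on $k$ with one that depends on $j$. Therefore
\begin{equation}\label{eq:Mi}
\operatorname{rank}M_i\le\rho,\qquad M_i(k,k)=1,\qquad
j\ne k,\ M_i(k,j)\ne0\ \Longrightarrow\ \psi_{j,i}\in Z_k .
\end{equation}

\emph{Step 2: placement.} Let $t=\lceil4\log K/\log K_*\rceil$. A greedy choice gives at least $(K_*^{1/3}/2)^t\ge K$ words in $[K_*]^t$, any two of which agree in at most $t/3$ positions. Give each of the $K$ users its own word $\mathbf{k}=(k_1,\dots,k_t)$. For now, let files have $S_*^t$ bits. For each user, the forms
\[
\Psi_{\mathbf{k},\mathbf{i}}=\psi_{k_1,i_1}\otimes\dots\otimes\psi_{k_t,i_t},\qquad \mathbf{i}\in[S_*]^t,
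\]
are a basis of all parities. Call $\mathbf{i}$ \emph{stored} if at least $t/3$ of its entries are at most $D$. User $\mathbf{k}$ caches $\Psi_{\mathbf{k},\mathbf{i}}(W_n)$ for all stored $\mathbf{i}$ and all $n$. The cached fraction is at most $2^t64^{-t/3}=2^{-t}$.

\emph{Step 3: delivery.} For each $\mathbf{i}$ that is not stored, define the $K\times K$ matrix
\[
M_{\mathbf{i}}(\mathbf{k},\mathbf{j})=\prod_{l:\ i_l>D}M_{i_l}(k_l,j_l).
\]
It has unit diagonal and rank at most $\rho^t$. Let $\beta_{\mathbf{j}}=\Psi_{\mathbf{j},\mathbf{i}}(W_{R_{\mathbf{j}}})$. The transmitter describes the vector $M_{\mathbf{i}}\widehat{\beta}$ by its coordinates in a fixed basis of the column space. This takes at most $\rho^t$ ternary symbols.

Suppose $\mathbf{j}\ne\mathbf{k}$ and $M_{\mathbf{i}}(\mathbf{k},\mathbf{j})\ne0$. More than $2t/3$ positions $l$ have $i_l>D$, and more than $t/3$ of these have $k_l\ne j_l$. At each of the latter positions, $\psi_{j_l,i_l}\in Z_{k_l}$ by \eqref{eq:Mi}. So the expansion of $\Psi_{\mathbf{j},\mathbf{i}}$ in the basis of user $\mathbf{k}$ involves only stored indices, and this user knows $\beta_{\mathbf{j}}$. It therefore recovers $\beta_{\mathbf{k}}$ from entry $\mathbf{k}$ of $M_{\mathbf{i}}\widehat\beta$. Doing this for each $\mathbf{i}$ gives its whole file. For large $K$, the \emph{total} number of broadcast bits is at most
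\[
2(S_*\rho)^t\le2K_*K^{4\delta/5}\le K^{\delta}.
\]

\emph{Step 4: one-bit files.} If $N<S_*^t$, broadcast the whole library, which has at most $K^{\delta}$ bits. Otherwise, pad the library with zeros and divide it into $\lceil N/S_*^t\rceil$ bundles of $S_*^t$ files. Treat the bundles as the files of Steps 2 and 3, and deliver to each user the bundle that contains its request. The broadcast has at most $K^{\delta}$ bits, and each cache has at most $2^{1-t}N$ bits. Finally, $2^{1-t}\le K^{-\eta}$ for $\eta=1/\log K_*$ and large $K$.
\end{proof}

\begin{corollary}\label{cor:allgamma}
For every $\delta\in(0,1)$ there is a constant $C$ such that, for all large $K$, all $N$ and all $\gamma\in[1/K,1]$,
\[
T\le K^{\delta}/\gamma\quad\text{is achievable with}\quad S\le(1/\gamma)^{C}.
\]
\end{corollary}
\begin{proof}
Theorem~\ref{thm:small} covers $\gamma\ge K^{-\eta}$, so let $\gamma<K^{-\eta}$. Define $\mu$ by $(1-2\mu)^{-1}=1+\delta/2$. Fix an integer $H$ with $H^{\mu}\ge2$, and a multiple $q$ of $H$ with $q^{\mu}/2\ge H^{1/\eta}$. The algorithm of \cite{MN} is a PDA with $q$ columns, star fraction $1/H$, delay at most $H-1$, and at most $2^q$ rows \cite{YCTC}. Apply Lemma~\ref{lem:product} to it with
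\[
t=\big\lceil(1+\delta/2)\log(1/\gamma)/\log H\big\rceil .
\]
The resulting PDA has at least $H^{t/\eta}\ge K$ columns. Its star fraction is at most $2^tH^{-(1-\mu)t}\le H^{-(1-2\mu)t}\le\gamma$. For large $K$, its delay is at most $H^t\le H\gamma^{-1-\delta/2}\le K^{\delta}/\gamma$, and its subpacketization is at most $2^{qt}\le(1/\gamma)^C$.
\end{proof}

For $N\ge K$ and $1/K\le\gamma\le1/2$, the optimal delay with unlimited file size is $\Theta(1/\gamma)$ \cite{MN}. Corollary~\ref{cor:allgamma} is thus within a factor $O(K^{\delta})$ of the information-theoretic optimum throughout this range.

\subsection{A consequence for pointer jumping}
In three-party pointer jumping, the input is an index $k\in[n]$, a map $R:[n]\to[n]$, and a string $x\in\{0,1\}^n$. The first player sees $(R,x)$ and the second sees $(k,x)$. Each sends one message. The third player sees $(k,R)$ and both messages, and must output $x_{R(k)}$. A lower bound of $\Omega(\sqrt n)$ bits is due to Wigderson (see \cite{BHK}). To our knowledge, the best earlier upper bound is $O(n\log\log n/\log n)$, proved for permutations in \cite{PRS} and, following \cite{BC}, for all maps in \cite{BS}.

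\begin{corollary}\label{cor:pj}
There is an absolute constant $\eta>0$ such that three-party pointer jumping has a deterministic protocol with $O(n^{1-\eta})$ bits, in which the two messages are sent simultaneously.
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:small} with $K=N=n$ and $\delta=1/2$, where we may assume $\eta\le1/2$. View $x$ as the library and $R$ as the list of requests. The first player sends the broadcast, of at most $\sqrt n$ bits. The second sends the cache of user $k$, of at most $n^{1-\eta}$ bits. The third runs the decoder of user $k$.
\end{proof}

Taking $R$ to be multiplication by a group element gives the same bound for the generalized addressing function of \cite{BGKL}, over every group of order $n$.

\subsection{Elevating the scheme to the $L$-antenna setting}
Our reduction can be combined with that of \cite{LE}. Consider the high-SNR MISO broadcast channel with $L$ antennas and perfect channel knowledge at all nodes, with delay normalized as in \cite{LE}. Assume that $L$ divides $K$, and that the channel is generic and stays fixed during delivery.

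\begin{corollary}
For all $\gamma,\delta\in(0,1)$ and large $K/L$, the delay $\exp((\log(K/L))^{\delta})$ is achievable with subpacketization at most $(K/L)^{\delta}$.
\end{corollary}
\begin{proof}
Form $K/L$ sets of $L$ receivers, and treat each set as one user of Corollary~\ref{cor:main}, with long subpackets in place of bits. For set $j$, apply \eqref{eq:beta} to each of its $L$ requested files, and encode the results with a Gaussian channel code. Precode the $L$ codewords with the inverse of the channel matrix of set $j$. Use this signal in place of $\widehat\beta_j$, and take the sum \eqref{eq:tx} over $\mathbb{C}$, scaled by a constant to meet the power constraint.

Statement \eqref{eq:key} holds for every file, and Lemma~\ref{lem:poly} holds with $a'_B\in\mathbb{Z}[1/2]\subset\mathbb{C}$. So the steps leading to \eqref{eq:final} remove the signals of all other sets, while the precoder removes those of the receiver's own set. The desired codeword remains, with noise whose variance does not grow with the SNR. Each symbol \eqref{eq:tx} therefore takes normalized time $1/S$.
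\end{proof}

\section{Conclusions}\label{sec:concl}
Up to a factor $K^{\delta}$ in delay, finite file size does not limit the gain of coded caching, even with one antenna and polynomially small caches. For fixed $\gamma$, files of $K^{\delta}$ bits reduce this factor to $\exp((\log K)^{\delta})$.

\subsection{Intuition on design}
As in \cite{LE}, subpacketization is small because the underlying algorithm only has to separate a few groups. The remaining interference is divided between two mechanisms. Parities over $\F_2$ place part of it inside the cache, and sums over $\F_3$ cancel the rest. Over a single field this could not work, since two matrices whose entrywise product is the $K\times K$ identity must have ranks whose product is at least $K$.

\subsection{Practicality and open questions}
The results are asymptotic. The constant $J$ is at least doubly exponential in $1/\delta$, and $\eta$ is extremely small, so the schemes are not proposed for practical values of $K$. When files are only a few bits long, the list of requests is also much longer than the broadcast, and the standard assumption that receivers know it is essential. We have not obtained constant delay unconditionally (Remark~\ref{rem:constant}), and we do not know the best exponent in Corollary~\ref{cor:pj}.

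\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:poly}}
Let $\Delta=s-\sum_i\ind{x_i=y_i}$ be the Hamming distance, and put
\[
P=\binom{\Delta+m-1}{m-1}\bmod 2,\qquad
Q=\prod_{i=1}^{w-1}\Big(1-\frac{\Delta}{im}\Big)=(-1)^{w-1}\binom{\Delta/m-1}{w-1}.
\]
Both equal $1$ at $\Delta=0$. By Lucas' theorem, $P=1$ exactly when $m$ divides $\Delta$. Since $\Delta<mw$, such a nonzero $\Delta$ is one of $m,2m,\dots,(w-1)m$, and then $Q=0$.

Before reduction, $P$ is integer-valued. For every odd prime $p$, the number $\Delta/m-1$ is a $p$-adic integer, and hence so are its binomial coefficients. So $Q$ takes values in $\mathbb{Z}[1/2]$. As polynomials in the Boolean variables $\ind{x_i=y_i}$, the two expressions have degrees less than $m$ and less than $w$. By M\"obius inversion, their multilinear coefficients are integer combinations of their values. These coefficients are the required $a_A$ and $a'_B$. \hfill\IEEEQED

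\subsection{Proof of Lemma~\ref{lem:frames}}
\emph{Matching vectors.} Let $h$ be a power of $2$, and put $g=h^{h^2-1}$ and $r=h^{3h}$. Apply Lemma~\ref{lem:poly}, with both degree parameters equal to $h$, to the $g$ strings of length $h^2-1$ over $[h]$. The matrix $\ind{x_A=y_A}$ has rank $h^{|A|}$. So the matrices $P$ over $\F_2$ and $Q$ over $\F_3$ have rank at most $\sum_{i<h}\binom{h^2-1}{i}h^i\le r$. Index them by $[g]$, and write $Q(i,j)=\langle\mathbf{u}_i,\mathbf{v}_j\rangle$ with $\mathbf{u}_i,\mathbf{v}_j\in\F_3^r$. Then
\begin{equation}\label{eq:mv}
\langle\mathbf{u}_i,\mathbf{v}_i\rangle=1,\qquad P(i,i)=1,\qquad
i\ne j,\ P(i,j)=1\ \Longrightarrow\ \mathbf{v}_j\in\mathbf{u}_i^{\perp}.
\end{equation}
Since $\log g/\log r\to\infty$, we can fix $h$ so that $(rm^2)^m\le\gamma g/2$. Put $d=m-1$, $w=rm$ and $s=mw-1$.

\emph{A standard position.} Let $\mathcal{A}$ be the family of $d$-subsets of $[s]$. For $A\in\mathcal{A}$, let $U_A\subset\F_3^s$ be the coordinate subspace on $A$. Let $V$ be spanned by $(r-1)d$ vectors with disjoint supports of size $m$; these fit because $(r-1)dm\le s$. Then $\dim V<w$, and $V\cap U_A=0$ for every $A\in\mathcal{A}$.

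Embed $\F_3^r\otimes\F_3^d$ in $\F_3^s$, and put $D_i=\mathbf{v}_i\otimes\F_3^d$ and $H_i=\mathbf{u}_i^{\perp}\otimes\F_3^d$. These spaces have dimensions $d$ and $(r-1)d$, and $D_i\cap H_i=0$. So for each $A$ and $i$ there is a matrix $\Gamma_{A,i}\in\mathrm{GL}_s(\F_3)$ with
\[
\Gamma_{A,i}U_A=D_i,\qquad \Gamma_{A,i}V=H_i .
\]

\emph{The bases and subspaces.} Identify $[J]$ with the set of pairs $p=(\Gamma,\iota)$, where $\Gamma\in\mathrm{GL}_s(\F_3)$ and $\iota:\mathcal{A}\to[g]$. Let $\mathbf{b}_{p,1},\dots,\mathbf{b}_{p,s}$ be the columns of $\Gamma$, and let $V_p=\Gamma V$.

\emph{The code.} Fix $A\in\mathcal{A}$. Partition $[J]$ according to the matrix $\Theta=\Gamma\,\Gamma_{A,\iota(A)}^{-1}$ and the values of $\iota$ on $\mathcal{A}\setminus\{A\}$. Each class has exactly $g$ members $p_1,\dots,p_g$, where $p_i$ has $\iota(A)=i$ and $\Gamma=\Theta\Gamma_{A,i}$. Thus
\[
V_{p_i}=\Theta H_i,\qquad \operatorname{span}\{\mathbf{b}_{p_j,l}:l\in A\}=\Theta D_j .
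\]
For $e=p_j$, let $c^{e,A}$ have the entry $P(i,j)$ at $p_i$, and zeros outside the class. Then $c^{e,A}_e=1$. If $i\ne j$ and $P(i,j)=1$, then $D_j\subseteq H_i$ by \eqref{eq:mv}, which gives \eqref{eq:frames}. For a set with fewer than $d$ elements, use the codeword of any $d$-set that contains it.

Let $\cC$ be the span of all the $c^{e,A}$. For each $A\in\mathcal{A}$ there are $J/g$ classes, and each class contributes dimension at most $\operatorname{rank}P\le r$. Hence
\[
\dim\cC\le s^d\,r\,\frac{J}{g}\le\frac{(rm^2)^m}{g}\,J\le\frac{\gamma J}{2},
\]
as required. \hfill\IEEEQED

\subsection{Two constructions of PDAs}
The first construction is a product with a threshold. It is in the spirit of the Hamming-distance constructions in \cite{AMS,WPC}.

\begin{lemma}\label{lem:product}
Suppose a PDA has $q$ columns, $S_0$ rows, delay at most $T_0$, and star fraction at most $\epsilon_0$. For every $\mu\in(0,1)$ and integer $t\ge1$, there is a PDA with at least $(q^{\mu}/2)^t$ columns, $S_0^t$ rows, delay at most $(T_0+1)^t$, and star fraction at most $\Pr[\mathrm{Bin}(t,\epsilon_0)\ge(1-\mu)t]$.
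\end{lemma}
\begin{proof}
A word of $[q]^t$ agrees in more than $\mu t$ positions with at most $2^tq^{(1-\mu)t}$ words. So a greedy choice gives at least $(q^{\mu}/2)^t$ words with pairwise agreement at most $\mu t$. These words are the columns, and the rows are $\cX^t$.

The cell $(\mathbf{x},\mathbf{u})$ is a star if $\pi(x_i,u_i)=*$ for at least $(1-\mu)t$ positions $i$. Otherwise its label is the word over the disjoint union $\Lambda\sqcup\cX$ whose $i$th entry is $\pi(x_i,u_i)$ if this is not a star, and $x_i$ if it is. The bounds on delay and star fraction follow.

Let distinct cells $(\mathbf{x},\mathbf{u})$ and $(\mathbf{x}',\mathbf{u}')$ have the same label. A label and a column determine the row, so $\mathbf{u}\ne\mathbf{u}'$. Take any of the at least $(1-\mu)t$ positions with $u_i\ne u'_i$. If the $i$th entry of the label is in $\Lambda$, then $\pi(x'_i,u_i)=*$ by \eqref{eq:pda}. If it is in $\cX$, then $x'_i=x_i$, and again $\pi(x'_i,u_i)=*$. So $(\mathbf{x}',\mathbf{u})$ is a star, and by symmetry so is $(\mathbf{x},\mathbf{u}')$.
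\end{proof}

The second construction adapts the geometric arguments of \cite{Behrend,FLN,AMS}.

\begin{lemma}\label{lem:ball}
For every $\theta\in(0,1)$ and all large $q$, there is a PDA with $q$ columns, star fraction at most $1/4$, subpacketization at most $q^{18/\theta}$, and delay at most $\exp((\log q)^{5\theta})$.
\end{lemma}
\begin{proof}
Let $\nu$ be the least integer with $\nu^{\theta\nu/3}\ge q$, and let $\kappa=\lceil\nu^{\theta}\rceil$. For large $q$, we have $\nu\le\log q$ and $\nu^{\theta\nu/3}\le q^2$.

\emph{Columns and rows.} A greedy choice gives at least $(\sqrt{\kappa}/2)^{\nu}$ vectors in $[\kappa]^{\nu}$ with pairwise Hamming distance at least $\nu/2$. Their squared Euclidean norms take at most $\nu\kappa^2$ values. So for large $\nu$, at least $q$ of them have equal norm, and we take $q$ of these as columns. The rows are $\cX=\{x\in\mathbb{Z}^{\nu}:\|x\|\le\nu^2\}$. Thus $|\cX|\le\nu^{3\nu}\le q^{18/\theta}$.

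\emph{Entries.} Let $\lambda=17\kappa\nu$. Put $\pi(x,u)=*$ if $|\langle x,u\rangle|>2\kappa\nu^2$, and $\pi(x,u)=x-\lambda u$ otherwise. The set $\cX$ is invariant under permutations and sign changes of the coordinates. So for uniform $x\in\cX$,
\[
\mathbb{E}\langle x,u\rangle^2=\|u\|^2\,\mathbb{E}\|x\|^2/\nu\le\kappa^2\nu^4 .
\]
By Markov's inequality, the star fraction is at most $1/4$.

If distinct cells $(x,u)$ and $(x',u')$ have the same label, then $u\ne u'$. Since the norms are equal, $\langle u-u',u\rangle=\|u-u'\|^2/2\ge\nu/4$. Hence
\[
\langle x',u\rangle=\langle x,u\rangle-\lambda\langle u-u',u\rangle\le2\kappa\nu^2-\tfrac{17}{4}\kappa\nu^2<-2\kappa\nu^2 .
\]
So $(x',u)$ is a star, and by symmetry so is $(x,u')$.

\emph{Delay.} Every label satisfies
\[
\|x-\lambda u\|^2\le\nu^4+68\kappa^2\nu^3+289\kappa^4\nu^3\le\nu^4(1+357\kappa^4/\nu).
\]
The number of lattice points in a ball of radius $R\ge\nu^2$ lies between the volumes of the balls of radii $R-\sqrt{\nu}$ and $R+\sqrt{\nu}$. Therefore, for large $q$,
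\[
\frac{|\Lambda|}{|\cX|}\le\Big(1+\frac{357\kappa^4}{\nu}\Big)^{\nu/2}
\Big(\frac{1+\nu^{-3/2}}{1-\nu^{-3/2}}\Big)^{\nu}
\le2\exp(179\kappa^4)\le\exp\big((\log q)^{5\theta}\big),
\]
which is the claimed delay.
\end{proof}

\end{document}
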